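\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\chr}{\mathbf{1}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Divergence of eigenfunction expansions]{Divergence of Laplace--Beltrami eigenfunction expansions on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Carleson's theorem does not extend to general compact Riemannian manifolds. Every closed manifold of dimension at least two carries a smooth metric for which the eigenfunction expansion of some continuous function diverges throughout an open set where the function vanishes. For this metric the Rademacher--Menshov condition is optimal. The proof reduces the problem to prescribing how a weight acts on a single eigenspace of the round sphere, which is done by means of difference relations and estimates for Jacobi polynomials.
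\end{abstract}

\maketitle

\section{Introduction}

Pointwise convergence of eigenfunction expansions is one of the oldest questions in harmonic analysis. Let $M$ be a closed Riemannian manifold of dimension $d$, and let $\opL\geq0$ be its Laplace--Beltrami operator, with eigenvalues $\lambda_0\leq\lambda_1\leq\dots$ and orthonormal eigenfunctions $e_0,e_1,\dots$. The partial sums of $f\in L^2(M)$ are
\[
S_\lambda f=\chr_{[0,\lambda]}(\opL)f=\sum_{\lambda_k\leq\lambda}\langle f,e_k\rangle e_k .
\]
If $d=1$, then $S_\lambda f\to f$ almost everywhere, by Carleson's solution \cite{Carleson} of Luzin's problem. Whether the same is true for $d\geq2$ is a long-standing question; see \cite{AIN} for its background. The known failure of norm convergence in $L^p$ for $p\neq2$ \cite{KST} does not decide it. The general positive result comes from the theory of orthogonal series \cite{Menshov,Rademacher} combined with Weyl's law (cf.\ \cite{Meaney1,MMP}).

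\begin{thm*}[Rademacher and Menshov]
If $\sum_k|\langle f,e_k\rangle|^2\log^2(2+\lambda_k)<\infty$, then $S_\lambda f\to f$ almost everywhere as $\lambda\to\infty$.
\end{thm*}

Menshov showed that the factor $\log^2$ cannot be improved for arbitrary orthonormal systems. His systems are built for that purpose, and we know of no earlier example showing that any unbounded factor is needed for the eigenfunctions of a smooth metric in their natural order.

A weaker property than almost everywhere convergence is Il'in's generalised localisation principle \cite{Ilin}, which asks for convergence almost everywhere only on open sets where $f$ vanishes. It holds on round spheres \cite{Meaney2}, and also in Euclidean space \cite{CS}.

\begin{thm*}[Carbery and Soria]
If $f\in L^2(\RR^d)$ vanishes on an open set $\Omega$, then the spherical partial Fourier integrals of $f$ tend to $0$ almost everywhere on $\Omega$.
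\end{thm*}

Our main result gives a negative answer to both Luzin's and Il'in's problems in the class of smooth closed manifolds. It also determines the exact convergence factor for this class.

\begin{thm}\label{thm:main}
Let $M$ be a closed manifold of dimension $d\geq2$ and let $\varepsilon_0\in(0,1)$. There are a $C^\infty$ Riemannian metric on $M$ and an open set $\Omega\subseteq M$, with $\vol(M\setminus\Omega)<\varepsilon_0\vol(M)$, that have the following property. For every nondecreasing $w:[0,\infty)\to[1,\infty)$ with $w(\lambda)=o(\log^2\lambda)$ as $\lambda\to\infty$, there is a continuous $f:M\to\CC$ such that
\[
f|_\Omega=0,\qquad \sum_k|\langle f,e_k\rangle|^2\,w(\lambda_k)<\infty,
\]
and
\[
\limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty\qquad\text{for every }x\in\Omega .
\]
If $M=S^2$, the metric can be chosen conformal to the round metric and arbitrarily close to it in the $C^\infty$ topology.
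\end{thm}

In higher dimensions the divergence set can be the whole manifold.

\begin{thm}\label{thm:everywhere}
For every $d\geq6$ there are a $C^\infty$ metric on the $d$-dimensional torus and a continuous function $f$ such that $\limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty$ at every point $x$.
\end{thm}

Our dual description of weights is in the spirit of the work of Horwich and Martini \cite{HM} on Bochner--Riesz means on Heisenberg-type groups. They reduce a maximal estimate to the interaction of a weight with one thin piece of the spectrum, and they study this interaction on the dual side. Two facts drive their argument. First, multiplication by a polynomial acts on the dual indices as a difference operator of finite range, so it barely enlarges spectral supports \cite[Sections 2 and 4]{HM}. Second, the dual action of their weights is described by Jacobi polynomials, which oscillate on one side of a transition point and are exponentially small on the other \cite[Sections 7 and 8]{HM}. The outcome is a `dual trace lemma', stating that the weight compressed to a thin spectral window is small.

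We use similar, classical facts on $S^2$ to show that the compression of a weight can be \emph{prescribed}. Let $\Pi$ be the projection onto the spherical harmonics of degree $l$, and let $\cH$ be spanned by about $l^{1/8}$ of them with consecutive orders. Given a self-adjoint operator $H$ on $\cH$, we find a real function $V$, supported in a thin ring and of size $e^{o(l)}$, such that
\[
\Pi(V\phi)=H\phi\qquad\text{for all }\phi\in\cH .
\]
A small conformal change of the metric in the direction $V$ then splits the eigenvalue $l(l+1)$ along any basis of $\cH$ and in any order that we choose. We choose a basis that imitates Menshov's example, which produces partial sums of size $\log l$.

This step must be repeated for infinitely many $l$, although the first perturbation may already destroy all multiplicities. Here the transition point is used. The elements of $\cH$ are exponentially small beyond a certain latitude, and we arrange that all earlier perturbations lie beyond it. Their effect is then $O(e^{-cl})$, which is negligible against the cost $e^{o(l)}$ of the new step.

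Two ingredients are borrowed. The logarithm arises from sums of Hilbert-matrix type, as in \cite{Menshov}. Prescribing spectral data by splitting a multiple eigenvalue is a device familiar from the work of Colin de Verdi\`ere \cite{CdV}. The estimates of \cite{HM} concern a different range of parameters, so we prove the ones that we need.

Our metrics are not real-analytic. We do not settle Luzin's problem for analytic metrics, and in particular not for flat tori or round spheres. We also do not know whether Theorem \ref{thm:everywhere} holds for surfaces.

\subsection*{Structure of the paper}
Section \ref{s:sphere} recalls some facts on spherical harmonics and describes our class of metrics. Section \ref{s:basic} constructs the basis with large partial sums. In Section \ref{s:single} we reduce both theorems to a statement about one eigenspace. In Section \ref{s:redux} this is reduced to the prescription lemma, which is proved in Section \ref{s:prescription}. The estimates for Jacobi polynomials used along the way are collected in Section \ref{s:jacobi}.

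\subsection*{Notation}
We write $\TT=\RR/2\pi\ZZ$. The letter $l$ denotes a sufficiently large integer. The symbols $\lesssim$, $\simeq$ and $O(\cdot)$ refer to constants independent of $l$. We write $A\lessapprox B$ if $A\leq C_\gamma e^{\gamma l}B$ for every $\gamma>0$.

\section{Analysis on the sphere}\label{s:sphere}

\subsection{Spherical harmonics}
In Mercator coordinates $(t,\theta)\in\RR\times\TT$, the round metric of $S^2$, its area element and its Laplacian are
\[
g_0=\sech^2t\,(dt^2+d\theta^2),\qquad dA=\sech^2t\,dt\,d\theta,\qquad \opL_0=-\cosh^2t\,(\partial_t^2+\partial_\theta^2).
\]
Set $E=l(l+1)$, and let $\Pi$ be the orthogonal projection onto $\ker(\opL_0-E)$. This space has an orthonormal basis $Y_m=y_m(t)e^{im\theta}$, $|m|\leq l$. For $m\geq0$,
\[
y_m(t)=\Bigl(\frac{2l+1}{4\pi}\,\frac{(l-m)!}{(l+m)!}\Bigr)^{1/2}\sech^mt\;\frac{d^mP_l}{dz^m}(\tanh t),
\]
where $P_l$ is the Legendre polynomial. Its $m$th derivative is a multiple of the Jacobi polynomial $P^{(m,m)}_{l-m}$.

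We use the following classical identities \cite[Chapter 14]{DLMF}. Let $0<m<l$ and $a_m=((l+m)(l-m+1))^{1/2}$. Then
\begin{gather}
y_m''+(E\sech^2t-m^2)\,y_m=0,\label{eq:ode}\\
a_my_{m-1}=m\sinh t\;y_m-\cosh t\;y_m',\label{eq:lower}\\
2m\sinh t\;y_m=a_{m+1}y_{m+1}+a_my_{m-1}.\label{eq:diff}
\end{gather}
The last identity says that multiplication by $\sinh t$ is a difference operator in the dual variable $m$. Moreover $y_m(0)=0$ if $l-m$ is odd, while
\begin{equation}\label{eq:equator}
y_m(0)^2=\frac{2l+1}{4\pi}\,4^{-l}\binom{l+m}{(l+m)/2}\binom{l-m}{(l-m)/2}\qquad\text{if $l-m$ is even.}
\end{equation}

\subsection{The spectral window}
Fix $T\geq2$. For $\tau\in[T+1,T+2]$ define
\[
m_0=\lfloor l\sech\tau\rfloor,\qquad N=\lfloor l^{1/8}\rfloor,\qquad \cH=\operatorname{span}\{Y_m: m_0\leq m<m_0+2N\}.
\]
We call $m\in\ZZ$ \emph{admissible} if $|m-m_0|\leq4N$. For such $m$,
\begin{equation}\label{eq:sizes}
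m=l\sech\tau+O(N),\qquad a_m=l\tanh\tau+O(N),
\end{equation}
so the transition points of \eqref{eq:ode} are close to $t=\pm\tau$. Let $\cB$ be the space of smooth functions on $S^2$ whose Fourier series in $\theta$ contains only admissible frequencies.

\subsection{The metrics}\label{ss:metrics}
Let $Z$ be a flat torus of dimension $d-2$ and volume $1$, which is a point if $d=2$. The torus $\TT\times Z$ embeds as a hypersurface in a coordinate ball of $M$. Using a tubular neighbourhood, we regard $[-T-3,T+3]\times\TT\times Z$ as a subset of $M$, and we fix a smooth metric $g_*$ on $M$ that equals $g_0+g_Z$ on this cylinder. A conformal change outside the cylinder makes the volume of its complement as small as we wish. For $M=S^2$ we take instead the standard inclusion and $g_*=g_0$. Functions of $(t,\theta)$ are regarded as functions on the cylinder that are constant along $Z$.

A \emph{perturbation} is a real function $W\in C^\infty(S^2)$, supported in $\{T+1\leq t\leq T+2\}$, with $|W|\leq1/2$. Let $g_W$ be the metric that equals $(1+W)g_0+g_Z$ on the cylinder and $g_*$ elsewhere, and let $\opL_W$ be its Laplace--Beltrami operator. If $u=u(t,\theta)$ is smooth and supported in $\{|t|<T+3\}$, then
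\begin{equation}\label{eq:conformal}
\opL_Wu=(1+W)^{-1}\opL_0u,\qquad \|u\|_{L^2(M,g_W)}\simeq\|u\|_{L^2(S^2)},
\end{equation}
uniformly in $W$.

\section{The basic lower bound}\label{s:basic}

For $\iota\in\{0,1\}$ and $0\leq k<N$, set $\theta_{\iota,k}=(2k+\iota)\pi/N$ and
\[
\phi_{\iota N+k+1}=N^{-1/2}\sum_{n=0}^{N-1}e^{-in\theta_{\iota,k}}\,Y_{m_0+\iota N+n}.
\]
The functions $\phi_1,\dots,\phi_{2N}$ form an orthonormal basis of $\cH$. For an interval of integers $K\subseteq\{1,\dots,2N\}$ we write
\[
F_K=N^{-1/2}\sum_{\nu\in K}\phi_\nu .
\]
The full sum is
\begin{equation}\label{eq:F}
F=F_{\{1,\dots,2N\}}=Y_{m_0}+Y_{m_0+N}.
\end{equation}

\begin{prop}\label{prp:basic}
For every $(t,\theta)$ with $|t|\leq T$ there is an interval $K$ such that $|F_K(t,\theta)|\gtrsim\log l$. The implicit constant depends only on $T$.
\end{prop}

\begin{proof}
Consider the kernel
\[
D(s)=\frac1N\sum_{n=0}^{N-1}e^{ins}=\frac{1-e^{iNs}}{2N}\,\bigl(1+i\cot(s/2)\bigr).
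\]
Let $\sigma\in[\pi/3,2\pi/3]$ be as in Lemma \ref{lem:cheb}, and choose $\iota\in\{0,1\}$ so that
\[
|1-(-1)^\iota e^{iN(\theta+\sigma)}|\geq1 .
\]
Let $s_k\in(0,2\pi]$ be congruent to $\theta+\sigma-\theta_{\iota,k}$ modulo $2\pi$. By Lemma \ref{lem:cheb}, there is $B\in\CC$ with $|B|\simeq1$ such that, for all $k$,
\[
N^{-1/2}e^{-i(m_0+\iota N)\theta}\,\phi_{\iota N+k+1}(t,\theta)=B\,D(s_k)+\overline B\,D(s_k-2\sigma)+O(N^2/l).
\]

We sum over those $k$ for which $s_k\leq1$. For these $k$, the point $s_k-2\sigma$ has distance at least $1$ from $2\pi\ZZ$. Hence the second and third terms contribute $O(1)$ in total. The factor $1-e^{iNs_k}$ does not depend on $k$ and has modulus at least $1$. Since the $s_k$ have spacing $2\pi/N$,
\[
\Bigl|\sum_{s_k\leq1}D(s_k)\Bigr|\geq\frac1{2N}\sum_{s_k\leq1}\cot(s_k/2)\gtrsim\log N\simeq\log l .
\]
The set $\{k:s_k\leq1\}$ is a union of at most two intervals, and one of them gives the required $K$.
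\end{proof}

\section{Reduction to a single eigenspace}\label{s:single}

The next statement realises the sums $F_K$ as spectral projections of one bounded function. It places no condition on the perturbation in the region $|t|>b$, and this allows it to be iterated. Fix a nonnegative, nonzero $\chi\in C_c^\infty(-T,T)$.

\begin{prop}\label{prp:step}
Let $T+1\leq\alpha<\tau<b\leq T+2$. For all large $l$ there are a perturbation $W^{(l)}$ supported in $\{\alpha<t<b\}$, a number $\delta^{(l)}>0$, and a function $f^{(l)}\in\cB$ supported in $\{t\in\supp\chi\}$, with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $W^{(l)}\to0$ in $C^\infty(S^2)$ as $l\to\infty$.
\item $\|f^{(l)}\|_{C^k}\leq C_k\,l^k$ for all $k\geq0$, where $C_k$ depends only on $k$, $T$ and $\chi$.
\item Let $W$ be any perturbation with $|W-W^{(l)}|\leq\delta^{(l)}$ on $\{|t|\leq b\}$. Then for every interval $K\subseteq\{1,\dots,2N\}$ there is an interval $I=(\lambda',\lambda'']\subseteq[E,2E]$ such that
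\[
\|\chr_I(\opL_W)f^{(l)}-F_K\|_{L^2(\{|t|<T+1\})}\leq e^{-\sqrt l}.
\]
\end{enumerate}
\end{prop}

We postpone the proof to Section \ref{s:redux} and first deduce the main results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega=\{|t|<T,\ t\notin\supp\chi\}$. Take $T$ large, $\supp\chi$ short, and $g_*$ as in Section \ref{ss:metrics}. Then $\Omega$ satisfies the volume condition for all the metrics $g_W$.

Let $b_j=T+1+2^{1-j}$ for $j\geq1$. We apply Proposition \ref{prp:step} with $\alpha=b_{j+1}$, $b=b_j$, $\tau=(b_j+b_{j+1})/2$ and $l=l_j$, and denote the resulting objects by $W_j$, $\delta_j$, $f_j$ and $E_j$. Given an integer $k_0\geq0$ and $\delta_0\in(0,1/2]$, we choose the $l_j$ inductively so large that
\[
l_{j+1}\geq l_j^{d+2},\qquad \|W_j\|_{C^{k_0+j}}\leq2^{-j}\min\{\delta_0,\dots,\delta_{j-1}\}.
\]
Then $W=\sum_jW_j$ is a perturbation with $\|W\|_{C^{k_0}}\leq\delta_0$. We use the metric $g_W$ and write $\opL=\opL_W$. As $k_0$ and $\delta_0$ are arbitrary, this also accounts for the assertion about $S^2$.

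On $\{|t|\leq b_j\}$ the functions $W_i$ with $i<j$ vanish, and $\sum_{i>j}|W_i|\leq\delta_j$. Thus part (iii) of Proposition \ref{prp:step} applies to $W$ for every $j$. From now on, constants are independent of $i$ and $j$.

Let $x$ be a point with $|t|\leq T$. Take $K$ from Proposition \ref{prp:basic} and the corresponding interval $I\subseteq[E_j,2E_j]$. Let $h$ be the product of $\chr_I(\opL)f_j-F_K$ with a fixed smooth cutoff that is supported in $\{|t|<T+1\}$ and equals $1$ on $\{|t|\leq T\}$. Elliptic regularity on $M$ and on $S^2$ gives $\|h\|_{H^{2d}}\lesssim l_j^{2d}$. By Sobolev embedding and interpolation,
\[
\|h\|_\infty\lesssim\|h\|_2^{1/2}\|h\|_{H^{2d}}^{1/2}\lesssim e^{-\sqrt{l_j}/2}\,l_j^d\lesssim1 .
\]
Hence there are constants $c,C>0$ such that
\begin{equation}\label{eq:diagonal}
|\chr_I(\opL)f_j(x)|\geq c\log l_j-C .
\end{equation}

We next claim that, for all intervals $I\subseteq[E_j,2E_j]$,
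\begin{equation}\label{eq:offdiagonal}
\|\chr_I(\opL)f_i\|_\infty\lesssim l_j^d\,\|\chr_I(\opL)f_i\|_2\lesssim1\qquad(i\neq j).
\end{equation}
The first inequality is again Sobolev embedding. If $i<j$, then
\[
\|\chr_I(\opL)f_i\|_2\leq E_j^{-d}\|\opL^df_i\|_2\lesssim(l_i/l_j)^{2d}\leq l_j^{-d}.
\]
Let $i>j$. The $\theta$-frequencies of $f_i$ are comparable to $l_i$, so $f_i=\partial_\theta\tilde f_i$, where $\tilde f_i$ is supported in $\{|t|<T\}$ and $\|\tilde f_i\|_2\lesssim l_i^{-1}$. For $v$ in the range of $\chr_I(\opL)$, integration by parts gives
\[
|\langle f_i,v\rangle|\lesssim l_i^{-1}\|\nabla v\|_2\lesssim l_i^{-1}l_j\|v\|_2\leq l_j^{-d}\|v\|_2 .
\]
This proves \eqref{eq:offdiagonal}.

Now let $w$ be given, and set $\gamma_j=\sup_{\lambda\geq l_j}w(\lambda)^{1/2}/\log\lambda$. Then $\gamma_j\to0$ and $\gamma_j\log l_j\geq1$. For all $\lambda\geq0$,
\[
w(\lambda)\leq\gamma_j^2\log^2(l_j+\lambda)\lesssim(\gamma_j\log l_j)^2\,(1+\lambda/l_j^2).
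\]
Since $\|f_j\|_2\lesssim1$ and $\langle\opL f_j,f_j\rangle\lesssim l_j^2$, it follows that $\|w(\opL)^{1/2}f_j\|_2\lesssim\gamma_j\log l_j$. Choose an infinite set $J$ of indices with $\sum_{j\in J}\gamma_j^{1/2}<\infty$, and define
\[
f=\sum_{j\in J}c_jf_j,\qquad c_j=\frac{1}{\gamma_j^{1/2}\log l_j}\leq\gamma_j^{1/2}.
\]
The series converges uniformly, $f$ vanishes on $\Omega$, and $w(\opL)^{1/2}f\in L^2(M)$. By \eqref{eq:diagonal} and \eqref{eq:offdiagonal}, for each $x\in\Omega$ and $j\in J$ there are $\lambda',\lambda''\geq E_j$ with
\[
|S_{\lambda''}f(x)-S_{\lambda'}f(x)|\geq c\,\gamma_j^{-1/2}-O(1).
\]
The right-hand side tends to infinity with $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:everywhere}]
By taking products with flat tori, we may assume that $d=6$. Let $X=(\RR/4\ZZ)\times\TT$, with Lebesgue measure. The latitude $r=\arcsin(\tanh t)$ identifies the sphere without its poles with a subset of $X$. We take $T=2$, so that $\{|r|\leq1\}\subseteq\{|t|\leq T\}$. The map $u\mapsto(\cos r)^{1/2}u$ is an isometry of $L^2(S^2)$ into $L^2(X)$, and it transforms $\opL_0$ into
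\[
-\partial_r^2-\cos^{-2}r\;\partial_\theta^2-\tfrac14(1+\cos^{-2}r).
\]
Fix a large constant $C_0$. Given a perturbation $W$, choose positive smooth functions $A(r)$ and $q(r,\theta)$ on $X$ such that
\[
A=\cos^{-2}r,\qquad q=C_0-\tfrac14(1+\cos^{-2}r)-W\qquad\text{on }\{|t|\leq T+3\},
\]
and set $\mathcal P=-\partial_r^2-A\,\partial_\theta^2+q$. Under the isometry, $\mathcal P-C_0$ acts as $\opL_0-W$ on this region.

By Remark \ref{rem:potential}, Proposition \ref{prp:step} holds for $\mathcal P-C_0$. The construction of $W$ and the proofs of \eqref{eq:diagonal} and \eqref{eq:offdiagonal} use only this proposition, Proposition \ref{prp:basic} and elliptic estimates. They therefore yield a perturbation $W$ and uniformly bounded functions $f_j\in C^\infty(X)$ for which both inequalities hold with $\mathcal P-C_0$ in place of $\opL$. The first holds at all points with $|r|\leq1$, and the second on all of $X$.

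On the torus $(\RR/4\ZZ)\times\TT^5$, with coordinates $(r,\theta_1,\vartheta_1,\theta_2,\vartheta_2,s)$, take the diagonal metric whose inverse has the entries
\[
1,\qquad A(r),\qquad q(r,\theta_1),\qquad A(r-2),\qquad q(r-2,\theta_2),
\]
followed by the reciprocal of their product. Its volume form is Lebesgue measure. Its Laplace--Beltrami operator acts on functions of the form $u(r,\theta_1)e^{i\vartheta_1}$ or $u(r-2,\theta_2)e^{i\vartheta_2}$ by applying $\mathcal P$ to $u$. The numbers $c_j=(\log l_j)^{-1/2}$ are summable, so
\[
f=\sum_{j\text{ odd}}c_jf_j(r,\theta_1)e^{i\vartheta_1}+\sum_{j\text{ even}}c_jf_j(r-2,\theta_2)e^{i\vartheta_2}
\]
is continuous. Every point satisfies $|r|\leq1$ or $|r-2|\leq1$. We apply \eqref{eq:diagonal} and \eqref{eq:offdiagonal} with $j$ odd in the first case and with $j$ even in the second. Since $c_j\log l_j\to\infty$, the partial sums of $f$ are unbounded at that point.
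\end{proof}

\section{Reduction to a prescription lemma}\label{s:redux}

In this section we derive Proposition \ref{prp:step} from the following result, which, like the dual trace lemmas of \cite{HM}, concerns the compression of a weight.

\begin{prop}\label{prp:prescribe}
Let $0<\alpha<\beta<\tau$. For all large $l$ and every self-adjoint operator $H$ on $\cH$, there is a real function $V\in C^\infty(S^2)$, supported in $\{\alpha<t<\beta\}$, which is a trigonometric polynomial in $\theta$ of degree less than $2N$ and satisfies
\[
\Pi(V\phi)=H\phi\quad\text{for all }\phi\in\cH,\qquad \|V\|_{C^k}\lessapprox\|H\|\quad\text{for each }k\geq0 .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prp:step}]
Fix $\alpha<\beta<\tau<\tau_1<\tau_2<\tau_3<b$. Define $H$ by $H\phi_\nu=-\nu\phi_\nu$, and let $V$ be given by Proposition \ref{prp:prescribe}. Set
\[
f^{(l)}=\sum_{m\in\{m_0,\,m_0+N\}}\frac{\chi(t)\,Y_m}{\langle\chi Y_m,Y_m\rangle}.
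\]
Part (ii) follows from Lemma \ref{lem:osc} on the interval $[-T,T]$. Multiplication by $\chi(t)$ preserves $\theta$-frequencies, so $\Pi f^{(l)}=F$ by \eqref{eq:F}.

The functions $f^{(l)}-F$ and $(\nu+V)\phi_\nu$ are annihilated by $\Pi$. They belong to $\cB$, because multiplication by $V$ moves $\theta$-frequencies by less than $2N$. On $\ker\Pi$, the operator $\opL_0-E$ has an inverse of norm at most $1$, which preserves smoothness and commutes with rotations in $\theta$. Hence there are $\psi_0,\dots,\psi_{2N}\in\cB$, with $L^2$ norms $\lessapprox1$, such that
\[
(\opL_0-E)\psi_0=f^{(l)}-F,\qquad(\opL_0-E)\psi_\nu=E(\nu+V)\phi_\nu\quad(1\leq\nu\leq2N).
\]

By Lemma \ref{lem:decay}, the $\phi_\nu$ are exponentially small on $\{|t|\geq\tau_2\}$. Since $f^{(l)}$ and $V$ vanish there, the same is true of the right-hand sides above. A second application of Lemma \ref{lem:decay} gives $\eta>0$ such that, with $\epsilon=e^{-\eta l}$,
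\[
\sup_{|t|\geq\tau_3}\bigl(|v|+|\partial_tv|\bigr)\lessapprox\epsilon^2
\]
whenever $v$ is one of the $\phi_\nu$ or $\psi_\nu$. Let $\xi\in C_c^\infty(-b,b)$ equal $1$ on $[-\tau_3,\tau_3]$. For the same functions $v$ we obtain
\begin{equation}\label{eq:commutator}
\|\opL_0(\xi v)-\xi\opL_0v\|_2\lessapprox\epsilon^2 .
\end{equation}

We now define
\[
W^{(l)}=\epsilon V,\qquad\delta^{(l)}=\epsilon^2,\qquad \Lambda_\nu=E(1+\epsilon\nu),\qquad u_\nu=\xi\,(\phi_\nu+\epsilon\psi_\nu).
\]
Part (i) holds because $\|V\|_{C^k}\lessapprox1$. Let $W$ be as in part (iii); all the following estimates are uniform in $W$. The choice of $\psi_\nu$ cancels the terms of first order in $\epsilon$:
\begin{equation}\label{eq:firstorder}
\bigl(\opL_0-\Lambda_\nu(1+\epsilon V)\bigr)(\phi_\nu+\epsilon\psi_\nu)=-\epsilon^2E\bigl(\nu V\phi_\nu+(\nu+V+\epsilon\nu V)\psi_\nu\bigr).
\end{equation}
Since $|W-\epsilon V|\leq\epsilon^2$ on $\supp\xi$, we deduce from \eqref{eq:conformal}, \eqref{eq:commutator} and \eqref{eq:firstorder} that
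\[
\|(\opL_W-\Lambda_\nu)u_\nu\|_2\lessapprox\epsilon^2 .
\]

For $K=\{\nu_1,\dots,\nu_2\}$, let $I=(\Lambda_{\nu_1}-\epsilon E/2,\ \Lambda_{\nu_2}+\epsilon E/2]$. Then $I\subseteq[E,E+3N\epsilon E]\subseteq[E,2E]$. Every $\Lambda_\nu$ has distance at least $\epsilon E/2$ from the endpoints of $I$. By the spectral theorem,
\[
\|\chr_I(\opL_W)u_\nu-\chr_K(\nu)\,u_\nu\|_2\leq\frac{2}{\epsilon E}\,\|(\opL_W-\Lambda_\nu)u_\nu\|_2\lessapprox\epsilon .
\]
As $\|u_\nu-\xi\phi_\nu\|_2\lessapprox\epsilon$, summation over $\nu$ gives
\begin{equation}\label{eq:projF}
\|\chr_I(\opL_W)(\xi F)-\xi F_K\|_2\lessapprox\epsilon .
\end{equation}

It remains to replace $\xi F$ by $f^{(l)}$. On $\supp\xi$ we have $|W|\lessapprox\epsilon$. Hence \eqref{eq:conformal}, \eqref{eq:commutator} and the equation for $\psi_0$ give
\[
\|(\opL_W-E)(\xi\psi_0)-(f^{(l)}-\xi F)\|_2\lessapprox\epsilon .
\]
The operator $\chr_I(\opL_W)(\opL_W-E)$ has norm at most $3N\epsilon E$, and therefore
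\[
\|\chr_I(\opL_W)(f^{(l)}-\xi F)\|_2\lessapprox\epsilon .
\]
Together with \eqref{eq:projF} this proves part (iii) for large $l$, because $\xi=1$ on $\{|t|<T+1\}$ and $\epsilon=e^{-\eta l}$.
\end{proof}

\begin{rem}\label{rem:potential}
The proof uses only that $\opL_W$ is self-adjoint and satisfies \eqref{eq:conformal}. It applies also to a self-adjoint operator that acts on the same functions as $\opL_0-W$. In that case we take $W^{(l)}=\epsilon EV$ and replace \eqref{eq:firstorder} by
\[
(\opL_0-\epsilon EV-\Lambda_\nu)(\phi_\nu+\epsilon\psi_\nu)=-\epsilon^2E(\nu+V)\psi_\nu .
\]
The remaining estimates are unchanged.
\end{rem}

\section{The prescription lemma}\label{s:prescription}

The matrix coefficients of a weight are its integrals against the products $y_my_{m+s}$. To prescribe them, we need a quantitative form of the linear independence of these products on a short interval. Let $m_1=m_0-2N$, and write
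\[
G_{s,n}=y_{m_1+n}\,y_{m_1+n+s}\qquad(0\leq s<2N,\quad 0\leq n<4N).
\]

\begin{lem}\label{lem:independence}
Let $U\subseteq(0,\tau)$ be a compact interval of positive length. For all large $l$, all $0\leq s<2N$ and all $c_0,\dots,c_{4N-1}\in\CC$,
\[
\sum_n|c_n|^2\lessapprox\int_U\Bigl|\sum_nc_nG_{s,n}\Bigr|^2dt .
\]
\end{lem}

\begin{proof}
Constants in this proof may depend on $U$ and $\tau$. Put $x=\sinh t$ and $U'=\sinh U$. We recall two classical facts about a polynomial $Q$ of degree at most $k$, where $k\geq1$ \cite[Chapter 5]{BE}. By Markov's inequality, $\sup_{U'}|Q'|\lesssim k^2\sup_{U'}|Q|$. Moreover, the coefficients of $Q$ are bounded by $C^k\sup_{U'}|Q|$.

Let $y=y_{m_1}$ and $\tilde y=y_{m_1-1}$. Iteration of the difference relation \eqref{eq:diff} gives
\[
y_{m_1+n}=p_n(x)\,y+\tilde p_n(x)\,\tilde y\qquad(0\leq n<6N),
\]
where $p_n$ has degree exactly $n$ and $\tilde p_n$ has degree at most $n$. By \eqref{eq:sizes}, the ratios $2m/a_{m+1}$ and $a_m/a_{m+1}$ are comparable to $1$. Thus the coefficients of these polynomials are at most $C^N$ in modulus, and the leading coefficient of $p_n$ is at least $C^{-N}$.

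Assume that $\max_n|c_n|=1$, and set $G=\sum_nc_nG_{s,n}$. Then
\[
G=Q_1(x)\,y^2+Q_2(x)\,y\tilde y+Q_3(x)\,\tilde y^2,\qquad Q_1=\sum_nc_n\,p_np_{n+s},
\]
with polynomials $Q_1,Q_2,Q_3$ of degree at most $10N$. Let $\mu=\max_i\sup_{U'}|Q_i|$. The product $p_np_{n+s}$ has degree exactly $2n+s$. Comparing the coefficients of $x^{2n+s}$ in the formula for $Q_1$, we find
\[
|c_n|\leq C^N\Bigl(\mu+\sum_{n'>n}|c_{n'}|\Bigr).
\]
Downward induction on $n$ gives $1\leq(1+C^N)^{4N}\mu$. Hence $\mu\geq e^{-CN^2}$.

Suppose that the maximum defining $\mu$ is attained at $x_0=\sinh t_0$. Take a subinterval of $U$ that contains $t_0$ and has length $C_1/l$, with $C_1$ as in Lemma \ref{lem:osc}(ii). On this subinterval, Markov's inequality and Lemma \ref{lem:osc}(i) show that
\[
G=Q_1(x_0)\,y^2+Q_2(x_0)\,y\tilde y+Q_3(x_0)\,\tilde y^2+O(\mu N^2/l).
\]
The vector $(y,\tilde y)$ has length comparable to $1$ there, and it meets the three lines spanned by $(1,0)$, $(0,1)$ and $(1,1)$. At one of these three points the quadratic form on the right has modulus $\gtrsim\mu$. Thus $\sup_U|G|\gtrsim e^{-CN^2}$.

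Finally, $|G'|\lesssim Nl$ on $U$ by Lemma \ref{lem:osc}(i). It follows that
\[
\int_U|G|^2\,dt\gtrsim\frac{e^{-3CN^2}}{Nl},
\]
and this suffices because $N^2\leq l^{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:prescribe}]
Choose a nonnegative $\zeta\in C_c^\infty(\alpha,\beta)$ that equals $1$ on an interval $U$. For each $s$, let $\Gamma_s$ be the real Gram matrix of the functions $G_{s,n}$ in $L^2(\zeta\,dA)$. By Lemma \ref{lem:independence}, $\|\Gamma_s^{-1}\|\lessapprox1$.

Set $H_{m',m}=\langle HY_m,Y_{m'}\rangle$ if both $Y_m$ and $Y_{m'}$ lie in $\cH$, and $H_{m',m}=0$ otherwise. Let $h_s$ be the vector $(H_{m_1+n+s,\,m_1+n})_{0\leq n<4N}$, and define
\[
V_s=\zeta\sum_n(\Gamma_s^{-1}h_s)_n\,G_{s,n},\qquad V=V_0+2\operatorname{Re}\sum_{0<s<2N}V_s(t)\,e^{is\theta}.
\]
The function $V$ is real, since $h_0$ is real. The bounds for $\|V\|_{C^k}$ follow from Lemma \ref{lem:osc}(i). By construction,
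\[
\langle VY_m,Y_{m+s}\rangle=\int_{S^2}V_s\,y_my_{m+s}\,dA=H_{m+s,m}
\]
for $0\leq s<2N$ and $m_0-2N\leq m<m_0+2N$.

Let $Y_m\in\cH$. Since $V$ is real and $H$ is self-adjoint, the last identity gives $\langle VY_m,Y_{m'}\rangle=H_{m',m}$ whenever $|m'-m|<2N$. For all other $m'$ both sides vanish. Therefore $\Pi(VY_m)=HY_m$.
\end{proof}

\section{Estimates for Jacobi polynomials}\label{s:jacobi}

We begin with the oscillatory region between the two transition points.

\begin{lem}\label{lem:osc}
Let $0<\beta<\tau$. For all large $l$ and all admissible $m$, the following hold on $[-\beta,\beta]$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $y_m^2+y_{m-1}^2\simeq1$, and $|y_m^{(k)}|\lesssim_kl^k$ for all $k\geq0$.
\item There is a constant $C_1$ such that, on every subinterval of length $C_1/l$, the vector $(y_m,y_{m-1})$ meets every line through the origin of $\RR^2$.
\item If $\chi\in C_c(-\beta,\beta)$ is nonnegative and nonzero, then $\int\chi\,y_m^2\,dt\gtrsim_\chi1$.
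\end{enumerate}
Apart from the indicated dependence, the constants depend only on $T$ and on a lower bound for $\tau-\beta$.
\end{lem}

\begin{proof}
Let $\omega=(E\sech^2t-m^2)^{1/2}$. By \eqref{eq:sizes}, $\omega\simeq l$ and $|\omega'/\omega|\lesssim1$ on $[-\beta,\beta]$. Introduce Pr\"ufer variables by $y_m=\rho\sin\varphi$ and $y_m'=\omega\rho\cos\varphi$, with $\rho>0$. From \eqref{eq:ode} we obtain
\[
\frac{\rho'}\rho=-\frac{\omega'}\omega\cos^2\varphi=O(1),\qquad \varphi'=\omega+\frac{\omega'}\omega\sin\varphi\cos\varphi\simeq l .
\]
By \eqref{eq:lower},
\begin{equation}\label{eq:pruefer}
y_{m-1}=\frac{m\sinh t}{a_m}\,\rho\sin\varphi-\frac{\omega\cosh t}{a_m}\,\rho\cos\varphi .
\end{equation}
The first fraction is bounded and the second is comparable to $1$. Hence
\[
y_m^2+y_{m-1}^2\simeq\rho^2\simeq\rho(0)^2\simeq y_m(0)^2+y_{m-1}(0)^2\simeq1,
\]
where the last step follows from \eqref{eq:equator} and Stirling's formula. In particular $|y_m'|\lesssim l$, and the bounds for higher derivatives follow by differentiating \eqref{eq:ode}. This proves (i).

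Since $\varphi'\simeq l$, every interval of length $C_1/l$ contains two zeros of $y_m$ if $C_1$ is large. By \eqref{eq:pruefer}, the quotient $y_{m-1}/y_m$ runs from $-\infty$ to $+\infty$ between consecutive zeros, which proves (ii). For the same reason, $\sin^2\varphi\geq1/2$ on a fixed proportion of any given interval once $l$ is large. This proves (iii).
\end{proof}

On the central band, the dependence on the order $m$ is almost trigonometric.

\begin{lem}\label{lem:cheb}
Let $|t|\leq T$ and $\sigma=\arccos(\sinh t/\sinh\tau)$. Then $\sigma\in[\pi/3,2\pi/3]$. For each $m\in\{m_0,m_0+N\}$ there is $B\in\CC$ with $|B|\simeq1$ such that
\[
y_{m+n}(t)=Be^{in\sigma}+\overline Be^{-in\sigma}+O(N^2/l)\qquad(0\leq n<N).
\]
The constants depend only on $T$.
\end{lem}

\begin{proof}
The bounds on $\sigma$ hold because $\sinh(T+1)\geq e\sinh T$. Define $B$ by requiring that
\[
r_n=y_{m+n}(t)-Be^{in\sigma}-\overline Be^{-in\sigma}
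\]
vanish for $n=-1$ and $n=0$. Since $\sin\sigma\simeq1$, Lemma \ref{lem:osc}(i) gives $|B|\simeq1$. By \eqref{eq:diff}, \eqref{eq:sizes} and Lemma \ref{lem:osc}(i),
\[
d_n:=r_{n+1}-2\cos\sigma\;r_n+r_{n-1}=O(N/l)\qquad(0\leq n<N).
\]
Solving this recurrence, we find
\[
r_n=\sum_{k=0}^{n-1}\frac{\sin((n-k)\sigma)}{\sin\sigma}\,d_k=O(N^2/l).\qedhere
\]
\end{proof}

Finally we prove exponential decay beyond the transition points, in a form that covers inhomogeneous equations.

\begin{lem}\label{lem:decay}
Let $\tau<\tau'<\tau''$. There is $\eta>0$ such that, for all large $l$ and all $v\in\cB$,
\[
\sup_{|t|\geq\tau''}\bigl(|v|+|\partial_tv|\bigr)\lessapprox e^{-\eta l}\|v\|_{L^2(S^2)}+\sup_{|t|\geq\tau'}|(\opL_0-E)v| .
\]
\end{lem}

\begin{proof}
By symmetry we consider only $t>0$. Denote the last supremum by $\mu$. Let $u(t)$ be the real or imaginary part of the $m$th Fourier coefficient of $v$ in $\theta$, where $m$ is admissible. By \eqref{eq:sizes}, there is $\kappa>0$ such that, on $[\tau',\infty)$,
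\[
|-u''+qu|\leq\mu,\qquad q=m^2-E\sech^2t\geq\kappa^2l^2\geq1 .
\]
Moreover $u(t)\to0$ as $t\to\infty$, because $m\neq0$ and $v$ is continuous at the pole.

Choose $s\in[\tau',(\tau'+\tau'')/2]$ with $|u(s)|\lesssim\|v\|_2$, and set
\[
\bar u(t)=|u(s)|\,e^{-\kappa l(t-s)}+\mu .
\]
Then $-\bar u''+q\bar u\geq\mu$ on $[s,\infty)$. The functions $\bar u\pm u$ are nonnegative at $s$ and at infinity, and they cannot have a negative interior minimum. Hence $|u|\leq\bar u$ on $[s,\infty)$.

With $\eta=\kappa(\tau''-\tau')/2$, this gives $|u|\lesssim e^{-\eta l}\|v\|_2+\mu$ on $[\tau'',\infty)$. On the same half-line,
\[
\sup|u'|\lesssim\sup|u|+\sup|u''|\lesssim l^2\sup|u|+\mu .
\]
Summing over the $O(N)$ admissible values of $m$ completes the proof.
\end{proof}

\end{document}
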